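\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\newcommand{\taubl}{\tau_{\mathrm{bl}}}

\title{\bf Approximating the cover time of every graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that approximates the cover time of any $n$-vertex graph within a factor $1+\eps$, in time $f(\eps)n^{C}$ with $C$ an absolute constant. For general graphs the best previous deterministic guarantee was a constant factor, due to Ding, Lee and Peres. The algorithm rests on a structure theorem: up to an $L^1$ error of $\eps\tcov$, the walk covers the graph when its local times at boundedly many vertices have passed explicit thresholds. The main step is to show that the $\delta$-blanket time is $(1+o(1))\tcov$ as $\delta\to0$, uniformly over all graphs.
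\end{abstract}

\section{Introduction}

Let $\taucov$ be the first time at which simple random walk on a connected graph $G=(V,E)$, with $n\ge2$ vertices, has been to every vertex. The cover time of $G$ is $\tcov=\max_v\E_v\taucov$. Simulation estimates it to any accuracy, while computing it exactly is \#P-hard \cite{Agh}. We study how well it can be approximated without randomness.

Kahn, Kim, Lov\'asz and Vu \cite{KKLV} achieved a factor $O((\log\log n)^2)$. Barlow, Ding, Nachmias and Peres \cite[Theorem 1.1]{BDNP} sharpened their upper bound to an entropy sum in the resistance metric, which has the right order in many examples. Ding, Lee and Peres \cite{DLP} then obtained a constant factor for all graphs, by proving that $\tcov\asymp|E|M^2$, where $M$ is the expected maximum of the Gaussian free field. Extending work of Ding \cite{Ding}, Zhai \cite{Zhai} showed that $\tcov\sim|E|M^2$ when the maximal hitting time is $o(\tcov)$. With Meka's algorithm for $M$ \cite{Meka}, this gives a factor $1+\eps$ for such graphs, in time $n^{\tilde O(1/\eps^2)}$. Approximation schemes are also known for trees \cite{FZ} and for some dense graphs \cite{CFP}.

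When the maximal hitting time is comparable to $\tcov$, as on a cycle or a critical random graph, $\taucov$ is not concentrated \cite{Aldous} and the asymptotic formula no longer applies. Two questions remain, the second of which was raised in \cite{DLP,Ding}:
\begin{description}
\item[(i)] What determines the cover time of an arbitrary graph to first order?
\item[(ii)] Is there a deterministic polynomial time $(1+\eps)$-approximation for all graphs?
\end{description}
We answer both.

\begin{theorem}\label{main}
There are a computable function $f$, an absolute constant $C$ and a deterministic algorithm which, given any connected graph on $n$ vertices and $\eps\in(0,1)$, runs in time $f(\eps)n^C$ and outputs a number $T$ with
\[ |T-\tcov|\le\eps\,\tcov\,. \]
\end{theorem}

Letting $\eps$ tend to $0$ slowly with $n$ gives a single polynomial time algorithm whose output is $(1+o(1))\tcov$. An exponent independent of $\eps$ is new even when the hitting time is $o(\tcov)$.

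The next two theorems hold for every finite connected network, with conductances $c_{xy}$. Put $c_x=\sum_yc_{xy}$ and $c_V=\sum_xc_x$, so that $c_V=2|E|$ for a graph. We give the walk exponential holding times of mean one, which does not change $\tcov$. The local time $L^x_t$ is the time spent at $x$ up to time $t$, divided by $c_x$. Write
\[ \sigma_z(\ell)=\inf\{t:L^z_t>\ell\}\,,\qquad \tau(b)=\inf\{t:\min_xL^x_t>b\}\,, \]
so that $\tau(0)=\taucov$.

\begin{theorem}\label{structure}
For every $\eps>0$ there is $N$ such that in every network one can find vertices $z_1,\dots,z_N$ and numbers $a_1,\dots,a_N$ satisfying
\[ \max_v\,\E_v\Big|\taucov-\max_{i\le N}\sigma_{z_i}(a_i)\Big|\le\eps\,\tcov\,. \]
\end{theorem}

The $z_i$ are the centers of resistance balls that cover $V$, and $\sqrt{2a_i}$ is slightly larger than the expected maximum of the free field on the $i$-th ball. This is a random walk analogue of the sparsification theorem of De, Nadimpalli, O'Donnell and Servedio \cite{DNOS} for Gaussian suprema, and we choose the balls from Talagrand's theorem as they do.

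The new difficulty is that $\taucov$ is a discontinuous function of the local times, since it distinguishes a tiny local time from zero. The following theorem removes this difficulty. Define the blanket time of Winkler and Zuckerman \cite{WZ} by $\taubl(\delta)=\inf\{t>0:\min_xL^x_t\ge\delta t/c_V\}$.

\begin{theorem}\label{blanket}
For every $\eps>0$ there is $\delta>0$ such that, for every network and every starting vertex $v$,
\[ \E_v\big[\tau(\delta\,\tcov/c_V)-\taucov\big]\le\eps\,\tcov
\quad\text{and}\quad
\E_v\big[\taubl(\delta)-\taucov\big]\le\eps\,\tcov\,. \]
\end{theorem}

It was proved in \cite{DLP} that blanket and cover times agree up to a factor depending on $\delta$. Theorem \ref{blanket} says that this factor tends to $1$ as $\delta\to0$. It is a uniform, finite version of a question of Croydon \cite{Croydon}, who asked which diffusions have positive local times everywhere immediately after the cover time. That property was established for the continuum random tree in \cite{ACMM}.

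Finally, we need to compute the thresholds. Let $R(x,y)$ be the effective resistance, and let $B(z,\rho)$ be the closed ball in this metric. The free field pinned at $z$ is the centered Gaussian process with $\eta_z=0$ and $\E(\eta_x-\eta_y)^2=R(x,y)$. For $A\subset V$ put $M(A)=\E\max_{x\in A}\eta_x$, which does not depend on $z$.

\begin{proposition}\label{gff}
Given a connected graph, a nonempty set $A\subset V$ and $\eps\in(0,1)$, one can compute $M(A)$ with error at most $\eps M(V)$ deterministically, in time $f(\eps)n^C$.
\end{proposition}

\section{Proof of Theorems \ref{main} and \ref{structure}}

We first collect the tools used throughout. We then deduce the two theorems from Theorem \ref{blanket} and Proposition \ref{gff}, which are proved in Sections \ref{secthin} and \ref{secgff}. The letters $c,C,C_0,\dots$ denote positive absolute constants.

\subsection{Preliminaries}

Let $g_F(x,y)$ be the expected local time at $y$ of the walk started at $x$ and stopped on hitting $F$. The free field pinned at $z$ has covariance
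\[ g_z(x,y)=\tfrac12\big(R(z,x)+R(z,y)-R(x,y)\big)\,. \]
For the walk started at $z$, the expected local time at any vertex at time $\sigma_z(\ell)$ is $\ell$. See \cite{LP} for electrical networks, and \cite{Tal} for the following Gaussian facts.
\begin{description}
\item[(G1)] If $A\subset B(z,\rho)$ and $\eta_z=0$, then $\max_A\eta$ has variance at most $\rho$. It deviates from $M(A)$ by $u$ or more in a given direction with probability at most $e^{-u^2/2\rho}$.
\item[(G2)] The resistance diameter of $A$ is at most $2\pi M(A)^2$. An $r$-separated subset of $A$ has at most $\exp(CM(A)^2/r)$ points (Sudakov).
\item[(G3)] The expected maximum of a centered Gaussian process is monotone in the variances of its increments (Sudakov--Fernique).
\item[(G4)] There are sets $T_k\subset V$ with $|T_k|\le2^{2^k}$ such that, for all $x$, $\sum_{k\ge0}2^{k/2}\sqrt{R(x,T_k)}\le C_0M(V)$ (Talagrand).
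\end{description}

Meka's algorithm \cite{Meka} takes $m$ vectors $v_i\in\mathbb Q^d$ and computes $\E\max_i\langle v_i,\xi\rangle$, for $\xi$ standard Gaussian, within a factor $1+\delta$ in time $\mathrm{poly}(d)\,m^{p(\delta)}$. (It is stated for $\E\max_i|\langle v_i,\xi\rangle|$; apply it to the differences $v_i-v_j$.) The free field of a graph has this form, with $v_x\in\mathbb Q^E$ the unit current flow from $x$ to a fixed vertex.

We use the second Ray--Knight theorem \cite{EKMRS} in the signed form that comes from Lupu's coupling \cite{Lupu}.

\begin{theorem}[{\cite[Section 2.5]{LST}}]\label{iso}
Start the walk at $z$, let $\sigma=\sigma_z(\ell)$, and let $\eta$ be an independent free field pinned at $z$. On an extension of the probability space there is another free field $\eta'$ pinned at $z$ such that, for all $x$,
\[ L^x_\sigma+\tfrac12\eta_x^2=\tfrac12\big(\eta'_x+\sqrt{2\ell}\big)^2\,,
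\qquad\text{and}\qquad \eta'_x+\sqrt{2\ell}>0\ \text{ if }L^x_\sigma>0\,. \]
\end{theorem}

The next lemma is a local form of the estimates in \cite{DLP,Ding,Zhai}.

\begin{lemma}\label{local}
Let $A\subset B(z,\rho)$, start the walk at $z$, and put $m=\min_{x\in A}L^x_{\sigma_z(\ell)}$. For $u>0$,
\begin{align}
\P\big(\sqrt{2m}>(\sqrt{2\ell}-M(A)+u)_+\big)&\le e^{-u^2/2\rho}\,,\label{up}\\
\P\big(\sqrt{2m}\le\sqrt{2\ell}-M(A)-u\big)&\le2e^{-u^2/8\rho}\,.\label{low}
\end{align}
\end{lemma}

\begin{proof}
Theorem \ref{iso} gives $\sqrt{2m}\le(\sqrt{2\ell}-\max_A(-\eta'))_+$, so (G1) implies \eqref{up}. If $x$ attains the minimum $m$, then $\sqrt{2m}\ge\sqrt{2\ell}-\max_A(-\eta')-|\eta_x|$. Since $x$ is independent of $\eta$, we have $\P(|\eta_x|\ge u/2)\le e^{-u^2/8\rho}$. Together with (G1) this proves \eqref{low}.
\end{proof}

Integrating \eqref{low} shows that, from any starting vertex,
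\begin{equation}\label{meanlocal}
\E\big[\text{local time at $z$ until }\min\nolimits_{x\in A}L^x_t>b\big]\le C\big(M(A)^2+\rho+b\big)\,.
\end{equation}

\noindent{\bf Normalization.} We multiply all conductances by a constant so that $\frac12\le M(V)\le1$. Meka's algorithm with fixed accuracy finds such a constant in polynomial time. We also speed up the walk by the factor $c_V$, without changing the local times accumulated along its path. With $\pi(x)=c_x/c_V$ we then have $t=\sum_x\pi(x)L^x_t$, and the walk jumps from $x$ to $y$ at rate $c_{xy}$ per unit of local time at $x$. The theorem $\tcov\asymp c_VM(V)^2$ of \cite{DLP} becomes $\tcov\asymp1$. It therefore suffices to make all additive errors small.

Since $\E_z\sigma_z(\ell)=\ell$, Markov's inequality and \eqref{low} give $\P_z(\tau(1)>C)\le\frac12$ for every $z$. Restarting the walk at multiples of $C$, we obtain, from any starting vertex,
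\begin{equation}\label{tail}
\P(\tau(k)>Ck)\le e^{-k}\quad(k=1,2,\dots)\,,\qquad \E\,\tau(b)^2\le C(1+b)^2\,.
\end{equation}

\subsection{A cover by resistance balls}

Let $0<\delta<1/30$ be rational and put $w=\lceil C_1/\delta\rceil$, with $C_1$ sufficiently large.

\begin{lemma}\label{cover}
Let $k_0\ge w$ and $k_1=k_0+w$. One can cover $V$ by balls $B_i=B(z_i,\rho_i)$ with radii of the form $\delta^22^{-k}$, $k_0\le k\le k_1$, using at most $8^{2^k}$ balls of radius $\delta^22^{-k}$. For a graph, the cover can be found in time polynomial in $n$ and $2^{k_1}$. It satisfies
\begin{equation}\label{sum}
\sum_i\exp\big(-(6\delta)^2/8\rho_i\big)\le\delta\,.
\end{equation}
\end{lemma}

\begin{proof}
Give each ball of radius $\delta^22^{-k-1}$, $k_0\le k\le k_1$, the cost $4^{-2^k}$. By (G4), every $x$ satisfies $R(x,T_k)\le\delta^22^{-k-1}$ for some $k$ in this range. So $V$ has a cover of cost at most $\sum_k2^{-2^k}\le1$.

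Let $Y$ be a maximal $\delta^22^{-k_1-1}$-separated set. The greedy algorithm for weighted set cover \cite{Chv} covers $Y$ at cost at most $1+\log|Y|$. By (G2),
\[ 1+\log|Y|\le C2^{k_1}\delta^{-2}\le C4^{k_0}k_0^2\le2^{2^{k_0}}\,. \]
Hence it uses at most $4^{2^k}2^{2^{k_0}}\le8^{2^k}$ balls with index $k$. Doubling the radii gives a cover of $V$. The sum in \eqref{sum} is at most $\sum_{k\ge k_0}8^{2^k}e^{-4.5\cdot2^k}\le\delta$.
\end{proof}

\subsection{Thresholds}

\begin{proof}[Proof of Theorem \ref{structure}]
Apply Lemma \ref{cover} with $k_0=w$, so that the number $N$ of balls is bounded in terms of $\delta$. Take any numbers $a_i$ with
\begin{equation}\label{window}
M(B_i)+6\delta\le\sqrt{2a_i}\le M(B_i)+12\delta\,,
\end{equation}
and put $\tau_a=\max_i\sigma_{z_i}(a_i)$. We claim that, from any starting vertex,
\begin{equation}\label{sandwich}
\P\big(\tau(0)\le\tau_a\le\tau(200\delta^2)\big)\ge1-4\delta\,.
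\end{equation}

Fix $i$, and apply Lemma \ref{local} with $u=6\delta$ to the walk after its first visit to $z_i$. By \eqref{low}, this part of the walk covers $B_i$ by time $\sigma_{z_i}(a_i)$, except with probability $2e^{-u^2/8\rho_i}$. Let $x\in B_i$ be a vertex to which it has given the least local time by then. By \eqref{up}, that local time is at most $(18\delta)^2/2$, except with probability $e^{-u^2/2\rho_i}$.

The vertex $x$ is independent of the walk before its first visit to $z_i$. The local time at $x$ in that earlier period is dominated by an exponential variable of mean $R(x,z_i)\le\rho_i$. So it is at most $u^2$, except with probability $e^{-u^2/\rho_i}$. The two contributions add up to less than $200\delta^2$, which forces $\sigma_{z_i}(a_i)\le\tau(200\delta^2)$. Summing the exceptional probabilities with \eqref{sum} proves \eqref{sandwich}.

As $a_i\le1$, both $\tau_a$ and $\tau(0)$ are at most $\tau(1)$. By \eqref{tail} and Cauchy--Schwarz,
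\begin{equation}\label{error}
\E|\tau_a-\taucov|\le\E\big[\tau(200\delta^2)-\tau(0)\big]+C\sqrt\delta\,.
\end{equation}
By Theorem \ref{blanket}, the right side tends to $0$ with $\delta$, uniformly in the network.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Find the balls as above. Use Proposition \ref{gff} to compute rationals $a_i$ with $|\sqrt{2a_i}-M(B_i)-9\delta|\le\delta$. Let $q=\lceil N/\delta^3\rceil$, and put $\tilde a_i=a_i\xi_i$, where each $\xi_i$ is the average of $q$ exponential variables of mean one, all independent of each other and of the walk.

We have $\E\sum_i(\xi_i-1)^2\le\delta^3$. Thus the $\tilde a_i$ satisfy \eqref{window} with probability at least $1-\delta$, and \eqref{tail} gives $\E\tau_{\tilde a}^2\le C$. So \eqref{error} also holds for $\tau_{\tilde a}$, with a larger $C$.

The expectation of $\tau_{\tilde a}$ can be computed exactly. Attach to the walk $N$ counters with values in $\{0,\dots,q\}$. The $i$-th starts at $0$ and, until it reaches $q$, increases at rate $q/a_i$ per unit of local time at $z_i$. Then $\tau_{\tilde a}$ is the time at which all counters equal $q$. This is a hitting time for a Markov chain with $n(q+1)^N$ states and rational rates, so one linear system gives $\E_v\tau_{\tilde a}$ for all $v$. We output the maximum over $v$, in the original time units. All estimates used are effective, so a suitable $\delta$ is computable from $\eps$.
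\end{proof}

\section{Local times at the cover time}\label{secthin}

In this section we prove Theorem \ref{blanket}. Fix the starting vertex $o$. Form a network $G^*$ by adding a vertex $*$, joined to each $x\in V$ with conductance $\kappa_x=\pi(x)+\mathbf 1_{\{x=o\}}$. Note that $\sum_x\kappa_x=2$. Run the walk on $G^*$ from $o$ until it hits $*$, let $L=(L^x)_{x\in V}$ be its total local times, and put
\[ \mu=\min_{x\in V}L^x\,,\qquad\Theta_r=\{x\in V:L^x\le r\}\,. \]

\begin{proposition}\label{thin}
As $\gamma\to0$, we have $\P(0<\mu\le\gamma)\to0$, uniformly over all normalized networks and all $o$.
\end{proposition}

We first show that when the walk covers $V$, the set $\Theta_r$ is usually made of boundedly many small pieces. Inserting one short loop near each piece then moves $\mu$ from $(0,r]$ into $(r,\Lambda r]$, at a bounded cost in probability. The latter intervals are disjoint along a geometric sequence of scales, so one of them has small probability.

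Until the end of the proof of Proposition \ref{thin}, the symbols $R$, $B$, $M$ and $g$ refer to $G^*$. Adding edges decreases resistances, so $M(V)\le1$ still holds, by (G3).

\subsection{The set of small local times}

Let $\psi$ be the free field on $G^*$ pinned at $*$, independent of the walk.

\begin{lemma}\label{anti}
For all $r>0$,
\[ \P\big(\mu>0,\ |\psi_x|\le\sqrt r\text{ for some }x\in\Theta_r\big)\le C\sqrt r\,. \]
\end{lemma}

\begin{proof}
Call this probability $p$. Apply Theorem \ref{iso} to $G^*$ with $z=*$ and $\ell=u^2/2$, where $u\in[1,2]$. With probability $\ell\kappa_oe^{-2\ell}\ge c$, the walk makes exactly one excursion from $*$, and this excursion starts at $o$. Given that, its local times on $V$ have the law of $L$.

If the event in the lemma also occurs, then every vertex is visited, so $\psi'+u$ is positive on $V$. At some vertex it equals $\sqrt{2L^x+\psi_x^2}\le\sqrt{3r}$. Therefore
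\[ cp\le\P\big(0<u+\min\nolimits_V\psi'\le\sqrt{3r}\big)\,. \]
The law of $\psi'$ does not depend on $u$, so the integral of the right side over $u\in[1,2]$ is at most $\sqrt{3r}$.
\end{proof}

Call a set \emph{$(N,r)$-simple} if it is a union of at most $N$ sets $A$, each with $M(A)\le N\sqrt r$.

\begin{lemma}\label{simple}
For every $\eps>0$ there is $N$ such that, for all $r\le1$,
\[ \P\big(\mu>0,\ \Theta_r\text{ is not $(N,r)$-simple}\big)\le\eps\,. \]
\end{lemma}

\begin{proof}
By Lemma \ref{anti} and Markov's inequality, it suffices to show that a deterministic set $\Theta\subset V$ with $\P(\min_\Theta|\psi|\le\sqrt r)\le K\sqrt r$ is $(N,r)$-simple, for some $N$ depending only on $K$.

Put $h=\frac12\sum_x\kappa_x\psi_x$. Since $\sum_yg_*(x,y)\kappa_y=1$ for $x\in V$, we have $\mathrm{Cov}(h,\psi_x)=\mathrm{Var}(h)=\frac12$. So $\phi=\psi-h$ is independent of $h$. As $\E\max_V|\phi|\le2M(V)\le2$, the event $\mathcal B=\{\max_V|\phi|\le8\}$ has probability at least $\frac34$. Let $\lambda$ be the Lebesgue measure of $\phi(\Theta)+[-\sqrt r,\sqrt r]$. The density of $h$ is bounded below on $[-9,9]$, so
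\begin{equation}\label{length}
\E[\lambda;\mathcal B]<k\sqrt r\,,\qquad\text{where }k=\lfloor CK\rfloor+1\,.
\end{equation}

Put $\rho=16k^4r$. If $R(x,y)\ge\rho$, then $\P(|\phi_x-\phi_y|\le2\sqrt r)\le1/(2k^2)$. If $\Theta$ contained $k$ points that were $\rho$-separated, then with probability at least $\frac12$ both $\mathcal B$ and $\lambda\ge2k\sqrt r$ would hold, contradicting \eqref{length}. Hence $\Theta$ is a union of fewer than $k$ sets of diameter at most $2\rho$.

Let $A$ be one of these sets, fix $z\in A$, and put $\eta=\phi-\phi_z$. For $\theta\in[0,1]$, the field $\eta$ has the law of $\theta\eta^1+\sqrt{1-\theta^2}\,\eta^2$, where $\eta^1,\eta^2$ are independent copies. Evaluate this sum at the maximizer of $\eta^1$ on $A$. By (G1), the result has mean $\theta M(A)$ and variance at most $2\rho$.

So for each $v\in[0,M(A)]$, with probability at least $\frac12$, the event $\mathcal B$ holds and some $x\in A$ has $|\eta_x-v|\le2\sqrt{2\rho}$. Let $v$ run through the multiples of $7\sqrt{2\rho}$ in this interval. Points found for different values of $v$ contribute disjoint intervals of length $2\sqrt r$ to $\lambda$. Thus
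\[ \E[\lambda;\mathcal B]\ge\frac{\sqrt r\,M(A)}{7\sqrt{2\rho}}\,. \]
By \eqref{length}, $M(A)\le40k^3\sqrt r$, and we may take $N=40k^3$.
\end{proof}

\subsection{Where to insert the loops}

The insertion sites must be recoverable from the modified walk, up to boundedly many choices. An arbitrary net does not ensure this, because a small set may be close to many of its points. We choose the sites with an auxiliary walk.

\begin{lemma}\label{sites}
For every $r>0$ there is a random map $s:V\to V$ such that $R(x,s(x))\le10r$ for all $x$, and
\[ \E|s(A)|\le\exp\big(C+CM(A)^2/r\big)\qquad\text{for all }A\subset V\,. \]
\end{lemma}

\begin{proof}
Partition $V$ into shells $\{x:kr\le R(*,x)<(k+1)r\}$, and run a walk $Y$ on $G^*$ forever. For a shell $S$, let $t_0$ be the time of the first visit to $S$. Let $t_{i+1}$ be the first time after $t_i$ at which $Y$ is at a vertex of $S$ at distance more than $10r$ from $Y_{t_i}$. For $x\in S$, set $s(x)=Y_{t_i}$ if the first visit to $x$ falls in $[t_i,t_{i+1})$.

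By (G2), any $A$ splits into at most $\exp(C+CM(A)^2/r)$ sets, each of diameter at most $r$ and contained in one shell. So it suffices to prove $\E|s(A)|\le C(1+M(A)^2/r)$ for such a set $A\subset S$.

Fix $y\in A$ and let $F=\{v\in S:R(v,y)>5r\}$. If $F$ is empty, then $s$ is constant on $S$. Otherwise, the strong Markov property and the definition of a shell give
\[ g_F(y,y)\ge\min_{v\in F}\big(g_*(y,y)-g_*(v,y)\big)
=\min_{v\in F}\tfrac12\big(R(v,y)+R(*,y)-R(*,v)\big)\ge2r\,. \]
Also $g_F(x,y)\ge g_F(y,y)-R(x,y)\ge\frac12g_F(y,y)$ for $x\in A$. Thus a walk started in $A$ hits $y$ before $F$ with probability at least $\frac12$. It then collects at $y$ an exponential local time of mean at least $2r$. Altogether, it collects local time $r$ at $y$ before hitting $F$ with probability at least $\frac14$.

Consider the successive trips of $Y$, each starting at a visit to $A$ and ending at the next visit to $F$. Let $U$ be the number of trips begun by the time $A$ is covered. Vertices of $S\setminus F$ are within $10r$ of each other, so a trip contains at most one of the times $t_i$ before its end. Hence $|s(A)|\le2U$.

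The event $\{U\ge j\}$ is determined when the $j$-th trip begins. Sum the local times at $y$ over the first $U$ trips, truncating each at $r$. By \eqref{meanlocal},
\[ \tfrac r4\,\E U\le r+\E[\text{local time at $y$ until $A$ is covered}]\le C(M(A)^2+r)\,.\qedhere \]
\end{proof}

\subsection{Inserting the loops}

\begin{proof}[Proof of Proposition \ref{thin}]
Fix $\eps>0$ and take $N$ from Lemma \ref{simple}. For a large constant $C_2$, put
\[ \Lambda=1+8C_2N^5\,,\qquad r\le r_0=\frac1{16\Lambda}\,,\qquad\ell=C_2N^3r\,,\qquad r'=\Lambda r=r+8N^2\ell\,. \]
Let $s$ be the map of Lemma \ref{sites} at scale $r$, independent of the walk. There is $N'$, depending only on $\eps$, such that $\P(|s(\Theta)|>N')\le\eps$ for every $(N,r')$-simple set $\Theta$. Apply Lemma \ref{simple} at the scales $r$ and $r'$. We can then fix a realization of $s$ for which the event
\[ \mathcal G=\big\{0<\mu\le r,\ \Theta_r\text{ is $(N,r)$-simple},\ |s(\Theta_{r'})|\le N'\big\} \]
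satisfies $\P(\mathcal G)\ge\P(0<\mu\le r)-3\eps$.

On $\mathcal G$, use a fixed rule to write $\Theta_r$ as a union of at most $N$ nonempty sets $A_i$ with $M(A_i)\le N\sqrt r$, and to pick $x_i\in A_i$. Let $Z=\{s(x_i)\}_i$. For each $z\in V$, let $b_z$ be the vector of local times of an independent walk on $G^*$, run from $z$ until $\sigma_z(\ell)$. Given $L$, each of the following fails with probability at most $\frac18$.
\begin{enumerate}
\item[(a)] None of the walks with $z\in Z$ visits $*$. Indeed, each does so with probability at most $2\ell$, and $2N\ell\le\frac18$.
\item[(b)] For every $i$, we have $b_{s(x_i)}>r$ throughout $A_i$. Indeed, (G2) gives $A_i\subset B(s(x_i),(10+2\pi N^2)r)$. So \eqref{low} bounds the failure probability for each $i$ by $1/(8N)$, if $C_2$ is large.
\item[(c)] For every $i$, we have $\sum_{z\in Z}b_z(x_i)\le8N^2\ell$. Indeed, this sum has mean at most $N\ell$.
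\end{enumerate}

For a fixed set $Z_0\subset V$, let $\Phi_{Z_0}(L)$ be the indicator of the event
\[ r<\mu\le r'\,,\qquad Z_0\subset s(\Theta_{r'})\,,\qquad|s(\Theta_{r'})|\le N'\,, \]
viewed as a function of the vector $L$. Suppose that $\mathcal G$, (b) and (c) hold, and replace $L$ by $L+\sum_{z\in Z}b_z$. The new minimum exceeds $r$, the set $\Theta_{r'}$ can only shrink, and it still contains every $x_i$. Hence $\Phi_Z(L+\sum_{z\in Z}b_z)=1$.

Now fix $z$, and cut the original walk at its first visit to $z$ and at $\sigma_z(\ell)$. By the strong Markov property, for any function $\Phi\ge0$,
\[ \E\big[\Phi(L+b_z);\,L^z>0,\text{ the walk defining $b_z$ avoids $*$}\big]=\E[\Phi(L);\,L^z>\ell]\le\E\Phi(L)\,. \]
Adding local time preserves the event $\{\mu>0\}$, so we may apply this successively for each $z\in Z_0$. Using (a)--(c), we get
\[ \tfrac12\,\P(\mathcal G,\ Z=Z_0)\le\E\Phi_{Z_0}(L)\,. \]
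For a given $L$, at most $2^{N'}$ sets $Z_0$ have $\Phi_{Z_0}(L)=1$. Summing over $Z_0$ yields
\[ \P(0<\mu\le r)\le3\eps+2^{N'+1}\,\P(r<\mu\le\Lambda r)\qquad\text{for all }r\le r_0\,. \]

Let $J=\lceil2^{N'+1}/\eps\rceil$. For at least one of the scales $r=r_0\Lambda^{-j}$, $1\le j\le J$, the last probability is at most $1/J$. Therefore $\P(0<\mu\le r_0\Lambda^{-J})\le4\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blanket}]
The vector $L$ has the law of the local times of the walk on $G$, stopped when $I_t=\sum_x\kappa_xL^x_t=t+L^o_t$ reaches an independent exponential variable of mean one. So, for $\gamma\le1$,
\[ \P(0<\mu\le\gamma)=\E\big[e^{-I_{\tau(0)}}-e^{-I_{\tau(\gamma)}}\big]
\ge\E\big[(\tau(\gamma)-\tau(0))\,e^{-I_{\tau(1)}}\big]\,. \]
By \eqref{meanlocal} and \eqref{tail}, $\E I_{\tau(1)}\le C$ and $\E\tau(1)^2\le C$. Hence, for every $K>0$,
\[ \E[\tau(\gamma)-\tau(0)]\le e^K\,\P(0<\mu\le\gamma)+C/\sqrt K\,. \]
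The first assertion now follows from Proposition \ref{thin}.

In our time units, $\taubl(\delta)\le\tau(b)$ whenever $\tau(b)\le b/\delta$. By \eqref{tail}, this gives $\E\taubl(\delta)^2\le C$ for all small $\delta$. It follows that
\[ \E\taubl(\delta)\le\E\tau(\gamma)+C\,\P(\tau(\gamma)>\gamma/\delta)^{1/2}\le\E\tau(\gamma)+C\sqrt{\delta/\gamma}\,. \]
Choosing first $\gamma$ and then $\delta$ proves the second assertion.
\end{proof}

\section{Proof of Proposition \ref{gff}}\label{secgff}

Meka's algorithm alone would give Theorem \ref{main} with an exponent depending on $\eps$. To remove this dependence, we use it only on a small power of $n$ many points. At finer scales we approximate the free field by processes indexed by trees.

\begin{lemma}\label{tree}
Let $H\ge2$ be an integer and let $n\ge n_0(H)$. Given $A\subset B(z,\rho)$, one can compute $M(A)$ with error at most $C\sqrt{\rho\log n/H}$, in time $n^C$.
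\end{lemma}

For the proof, rescale so that $\rho=1$, pin $\eta$ at $z$, and write $g=g_z$. Then $0\le g(x,y)\le g(x,x)\le1$ for $x\in A$ and $y\in V$. For $y\in A$, put
\[ U_q(y)=\{x\in A:g(x,y)\ge q\}\,. \]

\subsection{Level sets of the Green function}

Suppose that $x_1,\dots,x_k\in A$ satisfy $g(x_i,x_j)\le q$ for $i\ne j$, where $q\ge0$. The function $\frac1k\sum_ig(x_i,\cdot)$ vanishes at $z$ and is harmonic away from $z$ and the $x_i$. By the maximum principle,
\begin{equation}\label{maxp}
\frac1k\sum_{i=1}^kg(x_i,v)\le q+\frac1k\qquad\text{for all }v\in V\,.
\end{equation}
On a tree, the relation $g\ge q$ is transitive. The next lemma is a substitute for this in a general network.

\begin{lemma}\label{transitive}
Let $0<\beta\le1$, $q\ge2\beta$, $y\in A$ and $W\subset A$. The set
\[ W'=\{x\in W:g(x,y')\ge q\text{ for some }y'\in U_q(y)\} \]
is covered by at most $\beta^{-4}$ sets $U_{q-2\beta}(x_i)$ with $x_i\in W$.
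\end{lemma}

\begin{proof}
Take a maximal family $x_1,\dots,x_k\in W'$ with $g(x_i,x_j)<q-2\beta$ for $i\ne j$. The sets $U_{q-2\beta}(x_i)$ cover $W'$, so we need only bound $k$. Choose $y_i\in U_q(y)$ with $g(x_i,y_i)\ge q$, and put
\[ D_i=\{v\in V:g(x_i,v)>q-\beta\}\,. \]
This set contains $x_i$ and $y_i$, but not $z$. By \eqref{maxp}, each vertex lies in at most $1/\beta$ of the $D_i$.

We claim that if $x_i\ne y_i$, their effective conductance in the subnetwork induced on $D_i$ is at least $\beta$. Let $g'\le g$ be the Green function of the walk stopped on leaving $D_i$. The strong Markov property gives $g'(y_i,x_i)\ge g(y_i,x_i)-(q-\beta)\ge\beta$. Let $\mathcal C$ be the rate, per unit of local time at $y_i$, of excursions from $y_i$ that reach $x_i$ without leaving $D_i$. Then
\[ \beta\le g'(y_i,x_i)\le g'(y_i,y_i)\,\mathcal C\,g'(x_i,x_i)\le\mathcal C\,. \]
Deleting the edges that leave $D_i$ can only increase this rate, and turns it into the effective conductance in question. This proves the claim.

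The function $u=g(y,\cdot)$ has Dirichlet energy $g(y,y)\le1$. By the claim, its energy on the edges inside $D_i$ is at least $\beta(u(x_i)-u(y_i))^2$. Each edge is counted at most $1/\beta$ times, so $\sum_i(u(x_i)-u(y_i))^2\le\beta^{-2}$. By Cauchy--Schwarz and \eqref{maxp},
\[ q\le\frac1k\sum_iu(y_i)\le\frac1k\sum_iu(x_i)+\frac1{\beta\sqrt k}\le q-2\beta+\frac2{\beta\sqrt k}\,. \]
Hence $k\le\beta^{-4}$.
\end{proof}

\subsection{Comparison with trees}

\begin{proof}[Proof of Lemma \ref{tree}]
\emph{Step 1: building the trees.} We use ball growing, as in metric Ramsey theory \cite{BLMN}. Put $\beta=1/(2H^3)$. Given $K\subset A$ and $h\in\{1,\dots,H\}$, we find disjoint subsets of $K$, its \emph{children at level $h$}, such that:
\begin{enumerate}
\item[(a)] points in different children satisfy $g(x,y)<(h+1)/H$;
\item[(b)] each child is a singleton or is contained in some $U_{h/H}(y)$;
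\item[(c)] together the children contain at least $\beta^4n^{-1/H^2}|K|$ points.
\end{enumerate}

Make each $x\in K$ with $g(x,x)<(h+1)/H$ a singleton child, and let $W$ be the rest of $K$. Put $q_j=h/H+2\beta j$ for $0\le j\le H^2$. While $W$ is nonempty, proceed as follows. The numbers $b_j=\max_{y\in W}|U_{q_j}(y)\cap W|$ lie in $[1,n]$, so $b_{j-1}\le n^{1/H^2}b_j$ for some $j\ge1$. Make a set $U_{q_j}(y)\cap W$ of size $b_j$ a child. Then remove from $W$ every $x$ that has $g(x,y')\ge q_j$ for some $y'$ in this child; this includes the child itself. By Lemma \ref{transitive}, at most $\beta^{-4}b_{j-1}$ points are removed. Properties (a)--(c) follow.

Start from $A$ and apply this at levels $1,\dots,H$ in turn, each time to all sets of the previous generation. The last generation consists of singletons. Their union $W$ has at least $\beta^{4H}n^{-1/H}|A|$ points. Intersect all the sets with $W$ and discard empty ones. This gives a tree with root $W$, whose leaves are the points of $W$.

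Repeat the construction on $A\setminus W$, and so on. For $n\ge n_0(H)$ this partitions $A$ into at most $n^{2/H}$ classes, each with its tree. By (G1),
\[ 0\le M(A)-\max_WM(W)\le2\sqrt{\log n/H}\,. \]
It remains to estimate $M(W)$ for one class $W$.

\emph{Step 2: the comparison.} For a node $K$, let $d(K)$ be the effective resistance between $z$ and the set $K$, which is $0$ if $z\in K$. Let $\nu_K$ be the normalized equilibrium measure of $K$. It is a probability measure on $K$ whose potential $\sum_x\nu_K(x)g(x,\cdot)$ equals $d(K)$ on $K$ and is at most $d(K)$ everywhere. In particular, $K\subset U_q(y)$ implies $d(K)\ge q$.

Put $\eta_K=\sum_x\nu_K(x)\eta_x$, so that $\mathrm{Cov}(\eta_K,\eta_x)=d(K)$ for all $x\in K$. Consequently, if $K'$ is a child of $K$, then $\eta_{K'}-\eta_K$ has variance $d(K')-d(K)$ and is independent of $(\eta_x-\eta_{K'})_{x\in K'}$.

Place independent centered Gaussians with these variances on the edges of the tree. Let $\chi_x$ be their sum along the path from the root to the leaf $x$. If distinct leaves $x,y$ have their last common ancestor $K$ in generation $h$, then (a) and (b) give $g(x,y)<(h+2)/H\le d(K)+2/H$. Hence
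\[ \E(\chi_x-\chi_y)^2=g(x,x)+g(y,y)-2d(K)\le\E(\eta_x-\eta_y)^2+4/H\,. \]
Apply (G3) to $\chi$ and to $\eta$ plus independent noise of variance $2/H$ at each point. This gives $\E\max\chi\le M(W)+2\sqrt{\log n/H}$.

For the other direction, put $Y_K=\max_{x\in K}(\eta_x-\eta_K)$. Let $Y'_K$ be the corresponding maximum of the edge sums from $K$ to its leaves. We claim that if $K$ is $j$ generations above the leaves, then
\[ \P(Y_K>t)\le2^j\,\P(Y'_K>t)\qquad\text{for all }t\,. \]
This is clear for $j=0$. For a child $K'$ of $K$, let $p_{K'}$ be the probability that $Y'_{K'}$ plus the variable on the edge $KK'$ exceeds $t$. By induction and the independence noted above, $\P(\eta_{K'}-\eta_K+Y_{K'}>t)\le2^{j-1}p_{K'}$. Therefore
\[ \P(Y_K>t)\le2^{j-1}\min\Big(1,\sum_{K'}p_{K'}\Big)\le2^j\Big(1-\prod_{K'}(1-p_{K'})\Big)=2^j\,\P(Y'_K>t)\,. \]
At the root, the claim and Gaussian concentration of $\max\chi$ give $M(W)\le\E\max\chi+C\sqrt H$.

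\emph{Step 3: the computation.} The numbers $d(K)$ come from linear systems. Replace each edge variable by an integer variable in $[-n,n]$ whose probabilities are dyadic rationals with $O(\log n)$ bits. This can be done so that the two differ by at most $1$, except with probability $n^{-10}$. Then $\E\max\chi$ changes by at most $H+1$. The law of the new maximum is computed exactly from the leaves up, by convolving and multiplying distribution functions. For $n\ge n_0(H)$, the errors $C\sqrt H$ and $H+1$ are at most $\sqrt{\log n/H}$.
\end{proof}

\subsection{The coarse scales}

\begin{proof}[Proof of Proposition \ref{gff}]
We compute $M(A)$ with error $C\delta$ in the normalized network. If $n$ is smaller than a suitable function of $\delta$, apply Meka's algorithm directly.

Otherwise, let $p=p(\delta)\ge1$ be the exponent in that algorithm. Let $k_1$ be the largest integer with $2\cdot8^{2^{k_1}}\le n^{1/p}$, and apply Lemma \ref{cover} with $k_0=k_1-w$. This gives at most $n^{1/p}$ balls, all of radius at most $C(\delta)/\log n$, where $C(\delta)$ depends only on $\delta$. Discard the balls that miss $A$. By Lemma \ref{tree}, with $H$ depending only on $\delta$, we can compute rationals $M_i\ge0$ with $|M_i-M(A\cap B_i)|\le\delta$.

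By (G1) and \eqref{sum}, for $t\ge1$,
\[ \P\Big(\max_i\big|\max_{x\in A\cap B_i}(\eta_x-\eta_{z_i})-M(A\cap B_i)\big|>6\delta t\Big)\le2\delta^{t^2}\,. \]
Hence $M(A)$ is within $C\delta$ of $\E\max_i(\eta_{z_i}+M_i)$.

As in \cite{DNOS}, we simulate the constants $M_i$ by Gaussians. Choose integers $b=b(\delta)$ and $\lambda\ge1/\delta$ such that $|\E\max_{j\le b}\xi_j-\lambda|\le1$, where the $\xi_j$ are standard Gaussians, independent of each other and of $\eta$. Then $\E|\max_j\xi_j/\lambda-1|\le2\delta$. So the centered Gaussian process $(\eta_{z_i}+M_i\xi_j/\lambda)_{i,j}$ has expected maximum within $C\delta$ of $M(A)$. It has at most $bn^{1/p}$ indices, and Meka's algorithm evaluates its expected maximum in time $f(\delta)n^C$.
\end{proof}

\section{A concluding remark}

The function $f$ that our proof gives in Theorem \ref{main} is an iterated exponential of bounded height, so the algorithm is not practical. We do not know whether a deterministic algorithm can run in time polynomial in both $n$ and $1/\eps$, as it can for trees \cite{FZ}. The algorithm also estimates $\E_v\taucov$ for each given vertex $v$, but only with additive error $\eps\tcov$. We leave open a factor $1+\eps$ for starting vertices with $\E_v\taucov=o(\tcov)$.

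\end{document}
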